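\documentclass[notitlepage]{scrartcl}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\whp}{\textbf{whp}}
\newcommand{\dtv}{d_{\mathrm{TV}}}

\title{The cycle spectrum of the supercritical percolated hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Keep each edge of the $d$-dimensional hypercube independently with probability $c/d$, where $c>1$ is any constant. We prove that the cycle lengths of the resulting graph are typically exactly the even numbers between $4$ and its circumference. We also prove that the circumference is typically $(f(c)+o(1))2^d$, where $f(c)$ is the limit of the normalised circumference of $G(n,c/n)$. The proof shows that this limit exists for every $c>1$.
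\end{abstract}

\section{Introduction}

Long cycles in the binomial random graph $G(n,p)$ have been studied for half a century. Write $L(G)$ for the \emph{circumference} of a graph $G$, the length of its longest cycle. Ajtai, Koml\'os and Szemer\'edi~\cite{AKS81} proved that $L(G(n,c/n))$ is typically linear in $n$ whenever $c>1$. For large $c$, Frieze~\cite{F86} showed that a longest cycle misses only a $(1+o_c(1))c\e^{-c}$ fraction of the vertices. Anastos and Frieze~\cite{AF21} proved that $L(G(n,c/n))/n$ converges when $c$ is large enough, and Anastos~\cite{A23} extended this to $c\ge20$.

A finer invariant is the \emph{cycle spectrum} $\cL(G)$, the set of all cycle lengths in $G$. Alon, Krivelevich and Lubetzky~\cite{AKL22} showed that, for large $c$, the spectrum of $G(n,c/n)$ typically contains every length between any slowly growing function and $(1-o(1))$ times the circumference. Anastos~\cite{A23} found, for $c\ge 20$, the limiting probability that the spectrum has no gaps.

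The same questions are harder for the \emph{hypercube} $Q^d$, the graph on $\{0,1\}^d$ in which two vertices are adjacent if they differ in exactly one coordinate. Let $Q^d_p$ be obtained by keeping each edge of $Q^d$ independently with probability $p$. A giant component appears at $p=1/d$~\cite{AKS82,BKL92}, and a Hamilton cycle at $p=1/2$~\cite{CEGKO24}. Anastos, Diskin, Erde, Kang, Krivelevich and Lichev~\cite{ADEKKLa} proved that, for every $\eps>0$ and $c\ge c(\eps)$, \whp\footnote{With high probability: with probability tending to one as the number of vertices tends to infinity.} $Q^d_{c/d}$ has a cycle of length at least $(1-\eps)2^d$. In~\cite{ADEKKLb} they showed that it in fact has cycles of all even lengths from $4$ to $(1-\eps)2^d$. In both results $c(\eps)$ is polynomial in $1/\eps$. Very recently, Anastos~\cite{A26} showed that \whp{} $L(Q^d_{(1+\eps)/d})=\Theta(\eps^22^d)$ for every small constant $\eps>0$.

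It was asked in~\cite{ADEKKLb} whether, for large $pd$, the graph $Q^d_p$ is typically \emph{weakly even-pancyclic}, meaning that it has cycles of all even lengths up to its circumference. Our first result shows that this holds for every supercritical constant value of $pd$, and somewhat beyond.

\begin{thm}\label{thm:spectrum}
Fix $c>1$ and let $p=p(d)$ satisfy $c\le pd\le(\log d)/100$. Then, \whp{}
\[\cL(Q^d_p)=\{4,6,8,\ldots,L(Q^d_p)\}.\]
\end{thm}

Our second result locates the end of this progression.

\begin{thm}\label{thm:circ}
There is a continuous non-decreasing function $f:(1,\infty)\to(0,1)$ such that the following holds for every $c>1$.
\begin{enumerate}[\upshape(a)]
\item If $pd\to c$, then $L(Q^d_p)/2^d\to f(c)$ in probability.
\item If $pn\to c$, then $L(G(n,p))/n\to f(c)$ in probability.
\end{enumerate}
\end{thm}

Thus every asymptotic estimate for the circumference of $G(n,c/n)$ transfers to the hypercube. For example, \cite[Corollary~1.2]{AF21} gives
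\[f(c)=1-(c+1)\e^{-c}-c^2\e^{-2c}+O(c^6\e^{-3c})\qquad\text{as }c\to\infty.\]
Hence the main theorem of~\cite{ADEKKLb} holds with
\[c(\eps)=\log(1/\eps)+\log\log(1/\eps)+o(1)\qquad\text{as }\eps\to0,\]
and this is best possible. For constant $pd$, this also confirms in a sharp form the conjecture that $L(Q^d_p)\ge(1-\e^{-\Omega(pd)})2^d$ \cite[Conjecture~1.3]{ADEKKLa}. The proofs do not use the long cycles found in~\cite{A26,ADEKKLa}. To our knowledge, the existence of the limit in part (b) is new for $1<c<20$.

Some questions remain open. We expect Theorem~\ref{thm:spectrum} to hold with no upper bound on $p$, but our proof needs a large supply of isolated vertices and does not give this. We do not prove \cite[Conjecture~1.3]{ADEKKLa} when $pd\to\infty$. Finally, we obtain $f(c)$ as a limit of local parameters of the Poisson Galton--Watson tree, and have no explicit formula for it.

\paragraph{Structure of the paper.}
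Section~\ref{s:prelim} contains notation and auxiliary results. We prove Theorem~\ref{thm:circ} in Section~\ref{s:circ}, and use it to prove Theorem~\ref{thm:spectrum} in Section~\ref{s:spectrum}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
Logarithms are natural unless a base is given, and we ignore rounding where it is immaterial. For a graph $\Gamma$, we write $\Gamma_p$ for the random subgraph in which each edge is kept independently with probability $p$. The number of vertices of the host graph is always $n$, so $n=2^d$ for the hypercube. We identify $V(Q^d)$ with $\mathbb F_2^d$, with standard basis $e_1,\ldots,e_d$, and throughout we set
\[k=d^{0.7}.\]

The ball of radius $r$ around $v$ is $B(v,r)$. A vertex set is \emph{connected} if it induces a connected graph. The \emph{cycle rank} $\rho(H)$ of a multigraph $H$ is $|E(H)|-|V(H)|$ plus the number of components. It is additive over components, and it does not increase when edges are deleted or contracted. Total variation distance is denoted by $\dtv$.

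\subsection{Auxiliary results}
We use the Chernoff, Harris, Efron--Stein and bounded differences inequalities in their standard forms (see~\cite{AS16,BLM13}). In particular, a binomial variable with mean $\mu$ is at most $\mu/2$ with probability at most $\e^{-\mu/8}$. We also need the following facts.

\begin{lemma}\label{l:basic}
\begin{enumerate}[\upshape(a)]
\item In a graph of maximum degree $m$, each vertex lies in at most $(\e m)^{s-1}$ trees on $s$ vertices.
\item Every set of $s$ vertices of $Q^d$ spans at most $\frac12s\log_2s$ edges.
\item For large $d$, any two sets $A,B\subseteq V(Q^d)$ of size at least $n/d^{20}$ are at distance at most $d^{0.6}$.
\end{enumerate}
\end{lemma}

Part (a) is \cite[Lemma~2]{BFM98}, and (b) is Harper's inequality~\cite{H64}. For (c), the bounded differences inequality shows that the distance from a uniformly random vertex to $A$ deviates from its mean by $d^{0.6}/2$ or more with probability at most $2\exp(-d^{0.2}/2)<d^{-20}$. So each of $A$ and $B$ contains a vertex at which the deviation is smaller.

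\begin{theorem}[\cite{AKS82,BKL92} and {\cite[Theorem~1]{ADLZ25}}]\label{th:giant}
For every $c>1$ there is $y>0$ such that \whp{} $Q^d_{c/d}$ has exactly one component with at least $y2^d$ vertices, and this component has diameter $O(d)$.
\end{theorem}

In both proofs we connect sets through isolated vertices, since these avoid any cycle or path that we have already found. Let $G\subseteq Q^d$ be a spanning subgraph with set of isolated vertices $I$, and let $A,B\subseteq V(Q^d)\setminus I$ be disjoint. An \emph{$(A,B)$-link} is a path in $Q^d$ from $A$ to $B$, of length between $2$ and $k$, whose internal vertices all lie in $I$. Its edges are not edges of $G$.

\begin{lemma}\label{l:links}
Let $pd\le(\log d)/100$ and let $I$ be the set of isolated vertices of $Q^d_p$. Then, \whp{} the following hold.
\begin{enumerate}[\upshape(a)]
\item For all but $n/d^{20}$ vertices $u$, and every neighbour $v$ of $u$ in $Q^d$, there are at least $d^{0.9}$ indices $i$ with $e_i\ne u+v$ and $u+e_i,v+e_i\in I$.
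\item For all disjoint $A,B\subseteq V(Q^d)\setminus I$ of size at least $n/d^{15}$, there are at least $n/d^{4k}$ vertex-disjoint $(A,B)$-links.
\end{enumerate}
\end{lemma}
\begin{proof}
For each pair $u,v$ at distance at most $3$, allowing $u=v$, fix a shortest $u$--$v$ path $P$ in $Q^d$. Consider the translates $P+e_i$ over the at least $d-3$ directions $i$ not used by $P$. Each lies in $I$ with probability at least $(1-p)^{4d}\ge d^{-0.05}$. The translates are pairwise at distance at least two, so these events are independent. Call the pair \emph{deficient} if fewer than $d^{0.9}$ of the translates lie in $I$. This has probability at most $\exp(-d^{0.9}/4)$.

Call a vertex $x$ \emph{spoilt} if some vertex within distance $d^{0.6}+1$ of $x$ in $Q^d$ belongs to a deficient pair. This has probability at most $(d+1)^{d^{0.6}+4}\exp(-d^{0.9}/4)\le d^{-21}$. So \whp{} at most $n/d^{20}$ vertices are spoilt, which gives (a).

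For (b), we choose links greedily. Suppose that fewer than $n/d^{4k}$ have been chosen. At most $2n/d^{20}$ vertices are spoilt or within distance $k$ of a chosen link. By Lemma~\ref{l:basic}(c), there are $x\in A$, not among these vertices, and $y\in B$, joined in $Q^d$ by a path $x=x_0,\ldots,x_r=y$ with $r\le d^{0.6}$. As $x$ is not spoilt, each $x_j$ has a neighbour $w_j\in I$. For the same reason the pair $w_j,w_{j+1}$ is not deficient, so it is joined by a walk of length at most $5$ inside $I$. This gives an $x$--$y$ walk of length at most $5r+2\le k$ with all internal vertices in $I$. It contains a link, which avoids the chosen ones by the choice of $x$.
\end{proof}

\section{Proof of Theorem~\ref{thm:circ}}\label{s:circ}

We treat the two models together. Let
\[(\Gamma,m,S)=(Q^d,\;d,\;2^{d^{0.9}})\qquad\text{or}\qquad(\Gamma,m,S)=(K_n,\;n-1,\;n/\log n),\]
and let $G=\Gamma_p$ with $pm\to c>1$. In both cases $\Gamma$ is $m$-regular, and there is $\xi=o(1)$ such that every set of $s\le S$ vertices spans at most $\xi ms$ edges of $\Gamma$. For the hypercube this is Lemma~\ref{l:basic}(b). Moreover, for fixed $r$, the ball of radius $r$ in $G$ around a given vertex converges in distribution to the first $r$ generations of a Galton--Watson tree with offspring distribution $\mathrm{Poisson}(c)$. This follows from breadth-first exploration: while $O(1)$ vertices have been found, each has $m-O(1)$ potential new neighbours, and a further edge among them appears with probability $O(p)$.

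The proof has three steps:
\begin{itemize}
\item (Short paths) The largest number of vertices that can be covered by disjoint paths of large constant length is a local parameter. This defines $f(c)$ and gives the upper bound.
\item (Long paths) Any such family can be turned into a family of paths on $S^{0.9}$ vertices, with an arbitrarily small loss.
\item (One cycle) These paths can be joined by sprinkling with probability $o(1/m)$.
\end{itemize}
The plan of covering by paths and then merging them also underlies~\cite{A26,ADEKKLa}. The main new point is the second step, which works for every $c>1$, uses no sprinkling and loses almost nothing.

\paragraph{Finding short paths.}
We use a variant of Tutte's reduction of factors to matchings~\cite{T54}. Given a graph $H$, form a graph $H^*$ with two nodes $v_1,v_2$ for each vertex $v$, and two nodes $e_u,e_v$ for each edge $e=uv$. Its edges are the \emph{light} edges $v_1v_2$ and $e_ue_v$, and the \emph{heavy} edges $v_1e_v$ and $v_2e_v$ for $v\in e$. For a matching $M$ in $H^*$, let $h(M)$ be its number of heavy edges and $z(M)$ the number of nodes that it leaves uncovered. For a positive integer $\lambda$, set
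\[\Psi_\lambda(H)=\max_M\frac{h(M)-\lambda z(M)}2.\]

\begin{lemma}\label{l:psi}
Let $H$ be a graph on $n$ vertices.
\begin{enumerate}[\upshape(a)]
\item We have $\Psi_\lambda(H)\ge L(H)$, and adding an edge to $H$ changes $\Psi_\lambda$ by at most $\lambda+1$.
\item There is a union $F\subseteq H$ of vertex-disjoint cycles and at most $n/\lambda$ paths with $|E(F)|\ge\Psi_\lambda(H)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The light edges form a perfect matching, so $\Psi_\lambda(H)\ge0$. A cycle of length $\ell$ gives a perfect matching with $2\ell$ heavy edges. If an edge $e=uv$ is added to $H$, then any old matching extends by $e_ue_v$. Conversely, removing $e_u$ and $e_v$ destroys at most two heavy edges and uncovers at most two nodes. This proves (a).

Let $M$ be optimal. Then $\lambda z(M)\le h(M)\le2n$. Let $F$ consist of the edges $e=uv$ for which both $e_u$ and $e_v$ are covered by heavy edges, so $F$ has maximum degree at most two. If $e_v$ is covered by a heavy edge and $e=uv\notin F$, then $e_u$ is uncovered. Hence $2|E(F)|\ge h(M)-z(M)\ge2\Psi_\lambda(H)$. If $v$ has degree one in $F$, then one of $v_1,v_2$ is either uncovered or matched to a node $e_v$ whose partner $e_u$ is uncovered. Different $v$ give different uncovered nodes, so at most $z(M)\le2n/\lambda$ vertices have degree one.
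\end{proof}

The next lemma is proved by the local improvement method of Nguyen and Onak~\cite{NO08}; see also Elek and Lippner~\cite{EL10}.

\begin{lemma}\label{l:local}
There is a number $\psi_\lambda(c)$, depending only on $\lambda$ and $c$, such that $\Psi_\lambda(G)/n\to\psi_\lambda(c)$ in probability in both models.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:psi}(a) and the Efron--Stein inequality, $\Psi_\lambda(G)$ has variance $O(n)$. So it is enough to consider the expectation. Fix $\eps>0$, and obtain $H$ from $G$ by deleting all edges at vertices of degree greater than $\Delta$. The expected number of deleted edges is $O(n/\Delta)$, so we may fix $\Delta$ with $|\EE\Psi_\lambda(G)-\EE\Psi_\lambda(H)|\le\eps n$. Constants below depend only on $\eps,\Delta$ and $\lambda$.

Give the light and heavy edges of $H^*$ weights $2\lambda$ and $2\lambda+1$, respectively. A matching $M$ then has weight $w(M)=h(M)-\lambda z(M)+\lambda|V(H^*)|$. Let $M_0$ have maximum weight. For a large constant $t$, a \emph{move} for $M$ is a connected set $X$ of at most $t$ edges such that $M\triangle X$ is a matching of larger weight than $M$.

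Suppose that $w(M)<w(M_0)-\eps n$. The components of $M\triangle M_0$ are alternating paths and cycles. By deleting $O(n/t)$ edges from $M_0$, we obtain a matching $M_1$ such that each component of $M\triangle M_1$ has at most $t$ edges. If $t$ is large enough, then $w(M_1)\ge w(M)+\eps n/2$. Each component can be switched on its own and gains at most $(2\lambda+1)t$. So there are $\Omega(n)$ moves for $M$.

Now start from the empty matching and proceed in rounds. In each round, give every move an independent uniform label in $[0,1]$, and perform those moves whose label is smaller than the labels of all other moves sharing a node with them. Since $H^*$ has bounded degree, each move is performed with probability $\Omega(1)$. So the expected gain in a round is $\Omega(n)$ whenever $w(M)<w(M_0)-\eps n$. The weight never decreases and is $O(n)$. Therefore, after a constant number of rounds, the expected weight is at least $w(M_0)-2\eps n$.

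The probability that an edge belongs to the final matching is determined by a ball of constant radius around it. Summing the expected contributions of the nodes $v_1,v_2$ and $e_v$ for each $v$, we find a constant $r$ and a bounded function $g$ of rooted graphs such that, for every graph $G$,
\[\Big|\Psi_\lambda(H)-\sum_{v}g(B(v,r))\Big|\le\eps n.\]
The expectation of $g(B(v,r))$ converges to the same limit in both models. Hence all limit points of $\EE\Psi_\lambda(G)/n$, in both models and for all sequences with $pm\to c$, lie within $2\eps$ of one number. As $\eps$ was arbitrary, the lemma follows.
\end{proof}

We define
\[f(c)=\inf_{\lambda\ge1}\psi_\lambda(c).\]
By Lemma~\ref{l:psi}(a), \whp{} $L(G)\le(f(c)+\eps)n$ for every fixed $\eps>0$. As $G(n,c/n)$ \whp{} has a cycle of linear length~\cite{AKS81}, it follows that $f(c)>0$. It remains to prove the matching lower bound.

\paragraph{Finding long paths.}
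We need two properties of $G$: connected sets are almost trees, and most of them have many boundary edges. Estimates of both kinds are standard; see, for example, \cite{CP04,DEKK24}. Given $\kappa>0$, call a vertex \emph{crowded} if it lies in a connected set $W$ of $G$ with $|W|\le S$ and $\rho(G[W])>\kappa|W|$. Note that every vertex on a cycle of length less than $1/\kappa$ is crowded.

\begin{lemma}\label{l:typical}
\begin{enumerate}[\upshape(a)]
\item For fixed $\kappa>0$, the expected number of crowded vertices is $o(n)$.
\item For fixed $a,T,M$, the expected number of connected sets $W$ with $T\le|W|\le M$ that have fewer than $a$ edges of $G$ leaving them is at most
\[n\sum_{s\ge T}a(cs)^a(c\e^{1-c})^s+o(n).\]
\end{enumerate}
\end{lemma}
\begin{proof}
A crowded vertex lies in a tree on some number $s\le S$ of vertices whose vertex set spans $j=\lfloor\kappa s\rfloor+1$ further edges. By Lemma~\ref{l:basic}(a), a given vertex is therefore crowded with probability at most
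\[\sum_{s\le S}(\e mp)^{s-1}\binom{\xi ms}{j}p^j\le\sum_{s\ge1}\left(2\e c\left(\frac{2\e c\xi}{\kappa}\right)^{\kappa}\right)^s=o(1).\]
For (b), the expected number of $s$-vertex trees in $G$ is at most $n(\e mp)^{s-1}$. Given such a tree, the number of edges leaving its vertex set is asymptotically $\mathrm{Poisson}(cs)$. So it is less than $a$ with probability at most $a(cs)^a\e^{-cs}+o(1)$.
\end{proof}

Since $c>1$, we have $c\e^{1-c}<1$, so the sum in (b) decays exponentially in $T$.

In the next proof we give up a small fraction of the short paths and cut them into connectors, which we use to join the remaining paths by depth-first search. If the search got stuck often, then the edges running back to its stack would create too many cycles on few vertices. Such edges were used to find long cycles by Riordan~\cite{R14} and Krivelevich~\cite{K19}.

\begin{proposition}\label{p:long}
Let $\eta<1/10$ be the reciprocal of a positive integer. For large $n$, with probability at least $1-\eta$, the graph $G$ contains vertex-disjoint paths on $S^{0.9}$ vertices each, which together cover at least $(f(c)-12\eta)n$ vertices.
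\end{proposition}
\begin{proof}
We choose constants in the following order. Let $b=20/\eta^2$, and choose $a$ with $\PP[\mathrm{Bin}(a-2,\eta)<b]\le\eta^2$. Choose $T\ge2$ so that the sum in Lemma~\ref{l:typical}(b) is at most $\eta^4/T$. Choose $M\ge T$ so that $\PP[|B(v,7T)|>M]\le\eta^4/T$ for all large $n$. Finally, set
\[J=M/\eta,\qquad K=JT,\qquad\lambda=2K/\eta,\qquad\kappa=\eta/(10KM).\]
By Lemmas~\ref{l:local} and~\ref{l:typical} and Markov's inequality, the following hold with probability at least $1-6\eta^2-o(1)\ge1-\eta$:
\begin{enumerate}[(P1)]
\item $\Psi_\lambda(G)\ge(f(c)-\eta)n$;
\item there are $o(n)$ crowded vertices;
\item at most $\eta^2n/(3T)$ vertices $v$ have $|B(v,7T)|>M$;
\item at most $\eta^2n/(3T)$ connected sets $W$ with $T\le|W|\le M$ have fewer than $a$ edges leaving them.
\end{enumerate}
Fix a graph $G$ with these properties.

Take $F$ from Lemma~\ref{l:psi}(b). It has at most $\kappa n$ cycles of length at least $1/\kappa$, and its shorter cycles consist of crowded vertices. Cut the components of $F$ into paths on $K$ vertices, discarding fewer than $K$ vertices from each component. Then discard every path that contains a crowded vertex. We lose at most $K(n/\lambda+\kappa n)+o(n)$ vertices, so the resulting family $\cP$ covers at least $(f(c)-3\eta)n$ vertices. Divide each path of $\cP$ into $J$ \emph{segments} of $T$ vertices. The first $\eta J$ segments and the last $\eta J$ segments form its two \emph{ends}, and the rest is its \emph{middle}.

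\smallskip\noindent\emph{Cells.}
Take a rooted forest in $G$ which spans the components meeting $V(\cP)$ and whose roots are exactly the vertices of $V(\cP)$. As long as some non-root vertex has at least $T$ descendants (counting itself), take a deepest such vertex, remove its descendants from the forest, and call them a \emph{free cell}. When this stops, each segment together with what is left of the trees rooted in it forms a cell, which we say is \emph{attached} to the path containing the segment. The cells partition the components meeting $V(\cP)$. Each cell has at least $T$ vertices and induces a connected graph of diameter at most $3T$. In particular, there are at most $n/T$ cells.

Call an attached cell $X$ \emph{good} if
\begin{enumerate}[(G1)]
\item $|B(x,7T)|\le M$ for some $x\in X$;
\item neither $X$ nor any cell adjacent to $X$ contains a crowded vertex;
\item at least $a$ edges leave $X$.
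\end{enumerate}
The ball in (G1) contains $X$, every cell adjacent to $X$, and all neighbours of those cells. So if $X$ satisfies (G1), then $X$ and its adjacent cells have at most $M$ vertices in total, and each of these cells is adjacent to at most $M$ cells. By (P2), only $o(n)$ cells satisfy (G1) but not (G2). With (P3) and (P4), this shows that at most $\eta^2n/T$ attached cells are not good.

Let $X$ be a good cell attached to $P$. At least $a-2$ of the edges leaving $X$ are not edges of $P$. These edges enter distinct cells, none of which is attached to $P$ and no two of which are attached to the same path. Indeed, otherwise a cycle of length at most $K+6T+2<1/\kappa$ would meet $X$, contrary to (G2).

\smallskip\noindent\emph{Hubs and ports.}
\emph{Sacrifice} each path of $\cP$ independently with probability $\eta$. A \emph{hub} is a free cell or a cell attached to a sacrificed path. A \emph{port} is a good cell in an end of a non-sacrificed path which is adjacent to at least $b$ hubs. To each port we \emph{assign} exactly $b$ adjacent hubs. A path is \emph{active} if it is not sacrificed and at least half of the cells in each of its ends are ports.

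By the previous paragraph and the choice of $a$, a good cell in an end of a non-sacrificed path fails to be a port with probability at most $\eta^2$. So the expected number of inactive paths is at most
\[\frac{\eta n}K+\frac{2\eta^2n/T}{\eta J/2}=\frac{5\eta n}K.\]
Fix an outcome with at most this many inactive paths.

\smallskip\noindent\emph{The search.}
Let $\Lambda=S^{0.95}$. Initially all active paths are \emph{unvisited} and all hubs are \emph{unused}. We maintain a stack of paths, each having one end designated as its \emph{entrance} and the other as its \emph{exit}. In each step we apply the first of the following rules that fits.
\begin{enumerate}[(1)]
\item If the stack holds $\Lambda$ paths, remove all of them and call them a \emph{batch}.
\item If the stack is empty, push any unvisited path, with either end as its entrance. If there is no unvisited path, stop.
\item Let $P$ be the top path. If an unused hub is assigned both to a port in the exit of $P$ and to a port in an end of an unvisited path $P'$, then push $P'$ with that end as its entrance and mark the hub as used.
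\item Otherwise, pop $P$ and call it \emph{dead}.
\end{enumerate}
When the search stops, every active path is dead or in a batch. For consecutive paths $P,P'$ in a batch, the exit of $P$, the entrance of $P'$, and the two ports and the hub from rule (3) form a connected set. These sets are disjoint from one another and from the middles of active paths. So each batch yields a path in $G$ containing the middles of all its members, and different batches yield disjoint paths.

\smallskip\noindent\emph{Few paths die.}
Suppose, for a contradiction, that at least $\eta n/K$ paths die. Consider the pairs $(X,Y)$ in which $X$ is a port in the exit of a dead path and $Y$ is a hub assigned to $X$. There are at least
\[\frac{\eta n}K\cdot\frac{\eta J}2\cdot b=\frac{10n}T\]
such pairs. At most $n/K$ hubs are ever used, and each is in at most $M$ pairs. As $Mn/K\le n/T$, at least $9n/T$ pairs have a hub that is never used. From now on we consider only these pairs.

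For a hub $Y$ occurring in a pair, consider the dead paths with an exit port paired with $Y$, and let $P(Y)$ be the first of them to die. When $P(Y)$ is popped, all the others are on the stack. Indeed, they die later, and if one of them were still unvisited then rule (3) would apply.

Split the dead paths, in order of death, into groups of $\Lambda$, the last group possibly being smaller. There are at most $2n/(K\Lambda)$ groups. Let $\cD_i$ consist of the $i$-th group together with the dead paths that are still on the stack when its last member is popped. Then $|\cD_i|\le2\Lambda$. Let $\cY_i$ be the set of hubs $Y$ with $P(Y)$ in the $i$-th group. By the previous paragraph, if $(X,Y)$ is a pair and $Y\in\cY_i$, then $X$ is attached to a path of $\cD_i$.

Let $W_i$ be the union of the paths in $\cD_i$, their exit ports, and the hubs in $\cY_i$. By (G1),
\[|W_i|\le2\Lambda(K+JM)\le4\Lambda KM\le S.\]
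By (G2) and the choice of $\cP$, the set $W_i$ contains no crowded vertex. Applying this to each component of $G[W_i]$ gives $\rho(G[W_i])\le\kappa|W_i|$, and so
\begin{equation}\label{e:rank}
\sum_i\rho(G[W_i])\le8\kappa Mn\le n/T.
\end{equation}
On the other hand, contract each path of $\cD_i$ together with its exit ports to a vertex, and contract each hub of $\cY_i$ to a vertex. The resulting multigraph has $|\cD_i|+|\cY_i|$ vertices, and it has a separate edge for every pair whose hub is in $\cY_i$. Therefore
\[\sum_i\rho(G[W_i])\ge\frac{9n}T-\sum_i|\cD_i|-\sum_i|\cY_i|\ge\frac{9n}T-\frac{4n}K-\frac nT\ge\frac{4n}T,\]
contradicting~\eqref{e:rank}.

\smallskip
Thus at least $(f(c)-9\eta)n/K$ paths lie in batches, and their middles cover at least $(f(c)-11\eta)n$ vertices. Each batch yields a path on at least $\Lambda$ vertices. Cutting these paths into pieces on $S^{0.9}$ vertices loses only $o(n)$ vertices.
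\end{proof}

\paragraph{Finding one cycle.}
Proposition~\ref{p:long} requires only that $pm\to c$, so we can set aside a sprinkling probability of $o(1/m)$ at no cost.

\begin{proof}[Proof of Theorem~\ref{thm:circ}]
Fix $\eta$ as in Proposition~\ref{p:long}, with $\eta<f(c)/24$. Write $G=G_1\cup G_2$, where $G_1=\Gamma_{p_1}$ and $G_2=\Gamma_{p_2}$ are independent, $p_2=d^{-2}$ for the hypercube, and $p_2=n^{-3/2}$ for $K_n$. Then $p_1m\to c$. Suppose that $G_1$ contains paths $P_1,\ldots,P_N$ as in Proposition~\ref{p:long}. Let $A_i$ and $B_i$ be the first and the last $\eta S^{0.9}$ vertices of $P_i$.

If $\Gamma=K_n$, then $p_2|A_i||B_j|\ge n^{0.2}$. So \whp{} $G_2$ has an edge from $B_i$ to $A_{i+1}$ for every $i$ modulo $N$. This gives a cycle of length at least $(f(c)-14\eta)n$.

Now let $\Gamma=Q^d$, and assume also that $G_1$ satisfies Lemma~\ref{l:links}(b). Links are taken with respect to $G_1$. For disjoint index sets $X,Y$ of size at least $\eta N$, the sets $\bigcup_{i\in X}B_i$ and $\bigcup_{j\in Y}A_j$ have size $\Omega(n)$. So there are $n/d^{4k}$ disjoint links between them, each of which lies in $G_2$ independently with probability at least $d^{-2k}$. With probability at least $1-\exp(-n/(8d^{6k}))$, at least $n/(2d^{6k})$ of them lie in $G_2$. We have $N\le n/S^{0.9}$ and $d^{6k}=S^{o(1)}$. Hence a union bound over the at most $4^N$ choices of $X,Y$ shows that \whp{} the following holds:
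\begin{itemize}
\item[$(*)$] for all such $X,Y$, the graph $G_2$ contains more than $kN$ disjoint links from $\bigcup_{i\in X}B_i$ to $\bigcup_{j\in Y}A_j$.
\end{itemize}

We finish with the depth-first search argument of~\cite{BKS12}, run on the indices $1,\ldots,N$. Call a link in $G_2$ \emph{available} if its interior avoids all links used so far. If $i$ is on top of the stack and there is an available $(B_i,A_j)$-link with $j$ unvisited, use it and push $j$. Otherwise pop $i$. When the stack is empty, push any unvisited index. The interiors of the used links never contain more than $kN$ vertices.

At some moment the numbers of popped and of unvisited indices are equal. There is then no available $(B_i,A_j)$-link with $i$ popped and $j$ unvisited. So by $(*)$ both numbers are less than $\eta N$, and the stack holds at least $(1-2\eta)N$ indices. By $(*)$ again, there is an available $(B_i,A_j)$-link with $i$ among the top $\eta N$ and $j$ among the bottom $\eta N$ indices of the stack. The interiors of links consist of isolated vertices of $G_1$, so they avoid the paths. We obtain a cycle of length at least
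\[(1-4\eta)N\cdot(1-2\eta)S^{0.9}\ge(f(c)-18\eta)n.\]

In both models, then, $L(G)\ge(f(c)-18\eta)n$ with probability at least $1-\eta-o(1)$. As $\eta$ can be arbitrarily small, (a) and (b) follow.

The function $f$ is non-decreasing by the usual coupling, and $f(c)<1$ because of the isolated vertices. For continuity, let $c_j\to c$. Choose $n_1<n_2<\cdots$ with $|\EE L(G(n_j,c_j/n_j))/n_j-f(c_j)|\le1/j$. Applying (b) to a sequence with $pn\to c$ and $p(n_j)=c_j/n_j$ gives $f(c_j)\to f(c)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:spectrum}}\label{s:spectrum}

Fix $\gamma>0$ with $c(1-7\gamma)>1$, and let $\alpha=f(c)/2$. By Theorem~\ref{thm:circ} and monotonicity, \whp{} $L(Q^d_p)\ge\alpha n$. Since $Q^d$ is bipartite, it is enough to find all even lengths in the following three intervals:
\begin{itemize}
\item (Short cycles) $I_1=[4,2^{\gamma d}]$;
\item (Medium cycles) $I_2=[2^{\gamma d},n/d^6]$;
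\item (Long cycles) $I_3=[n/d^6,L(Q^d_p)]$.
\end{itemize}
The statements for $I_1$ and $I_2$ are monotone in $p$, so for these we assume that $p=c/d$.

\paragraph{Finding short cycles.}
As in~\cite{ADEKKLb}, we join two paths in parallel subcubes. The monotone paths used there for longer cycles require large $c$. We use depth-first search instead, analysed as in~\cite{KS13}, and we match the endpoints by the Cauchy--Schwarz inequality.

\begin{proof}[Proof of Theorem~\ref{thm:spectrum} for the lengths in $I_1$]
Fix $1\le\ell\le2^{\gamma d}$, and let $D=(1-5\gamma)d$ and $s=d^2\ell$. Run depth-first search on $Q^D_p$, querying edges as they are needed and taking each new root to be the first undiscovered vertex in a fixed order. Stop when the stack spans a path of length $\ell$, or when $s$ vertices have been discovered. At most $ds$ edges are queried.

If no path is found, then at least $s-\ell$ discovered vertices have left the stack. All edges from these to undiscovered vertices have been queried. By Lemma~\ref{l:basic}(b), the number of queries is then at least
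\[D(s-\ell)-s\log_2s\ge(1-7\gamma)ds,\]
while fewer than $s$ answers are positive. As $c(1-7\gamma)>1$ and $s\ge d^2$, this has probability $o(1)$. So a path is found with probability at least $1/2$. Its first vertex is among the first $s$ in the order, so its ordered pair of endpoints takes at most $s2^D$ values.

A \emph{trial} runs this search in each of two fixed adjacent copies of $Q^D$ in $Q^d$. If both searches find paths and these have corresponding endpoints, the trial queries the two edges joining the endpoints. It \emph{succeeds} if both are present, in which case there is a cycle of length $2\ell+2$. A trial makes at most $t=3ds$ queries. By the Cauchy--Schwarz inequality, it succeeds with probability
\[q\ge\frac{p^2}{4s2^D}.\]

Perform $r=n/(4t^2)$ trials in turn, each translated by an independent uniformly random vector $z\in\mathbb F_2^d$. Abort a trial if it is about to query an edge that an earlier trial has queried. Condition on the earlier trials, and let $F$ be the set of at most $rt$ edges that they queried. Until it is aborted, the next trial behaves like a trial on a fresh copy of $Q^d_p$. For the latter, the queried set is $E_0+z$, where $E_0$ and the outcome are independent of $z$. Given $E_0$, the set $E_0+z$ meets $F$ with probability at most $2t|F|/n\le1/2$. So each trial succeeds with conditional probability at least $q/2$. Hence there is no cycle of length $2\ell+2$ with probability at most
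\[\exp(-qr/2)\le\exp\left(-\frac{2^{5\gamma d}}{288d^4s^3}\right)\le\exp\left(-\frac{2^{2\gamma d}}{288d^{10}}\right).\]
A union bound over $\ell$ completes the proof.
\end{proof}

\paragraph{Finding medium cycles.}
Here we use the construction of~\cite{ADEKKLb}, with Theorem~\ref{thm:circ} supplying the long cycle.

\begin{proof}[Proof of Theorem~\ref{thm:spectrum} for the lengths in $I_2$]
Fix an even $\ell\in I_2$, and partition $Q^d$ into $d^4$ subcubes of equal dimension. We show that each contains a cycle of length $\ell$ with probability $\Omega(d^{-2})$. All of them then fail with probability $\exp(-\Omega(d^2))$, which allows a union bound over $\ell$.

Split one such subcube into $Q_{00},Q_{10},Q_{01},Q_{11}$ according to two of its coordinates. These have dimension $D=(1-o(1))d$. By Theorem~\ref{thm:circ}, \whp{} $(Q_{00})_p$ has a cycle of length at least $\alpha2^D>n/d^6$. Take a subpath $P$ of length $\ell-d^3$, with endpoints $u,v$, and let $u',v'$ be their neighbours in $Q_{10}$.

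Fix $c'\in(1,c)$ and apply Theorem~\ref{th:giant} to $(Q_{10})_{c'/D}$, which we view as a subgraph of $(Q_{10})_p$. By symmetry and Harris' inequality, $u'$ and $v'$ both lie in components with at least $y2^D$ vertices with probability at least $y^2-o(1)$. So, with probability $\Omega(1)$, they are joined in $(Q_{10})_p$ by a path of length at most $d^2$. The edges $uu'$ and $vv'$ are both present with probability $p^2$. If all this happens, we have a cycle containing $P$ whose length is even and lies in $[\ell-d^3,\ell]$.

Finally, $P$ contains $\ell/3$ disjoint edges. Each can be replaced by a path of length three through $Q_{01}$, independently with probability $p^3$. As $\ell\ge2^{\gamma d}$, \whp{} at least $d^3$ of these replacements are possible. Making the right number of them gives a cycle of length $\ell$.
\end{proof}

\paragraph{Finding long cycles.}
Let $G=Q^d_p$, where now $c\le pd\le(\log d)/100$. Ordinary sprinkling cannot reach the top of the spectrum, because it increases the circumference. We replace it by two lemmas. The first shows that a longest cycle can be shortened by two, many times over.

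A \emph{flap} of $G$ is a path $uu'v'v$ in $G$ such that $uv\in E(G)$, the vertices $u',v'$ have degree two, and $u,v$ have degree at least three. The edge $uv$ is its \emph{base}. Distinct flaps are edge-disjoint, and no base is an edge of a flap.

Let $C$ be a cycle of length greater than six. If $C$ contains an edge of a flap, then it contains the whole flap but not its base. Also, the flaps on $C$ have distinct bases. So replacing any $j$ of them by their bases gives a cycle of length $|C|-2j$.

\begin{lemma}\label{l:flaps}
\textbf{Whp} every longest cycle of $G$ contains at least $n/d^4$ flaps.
\end{lemma}
\begin{proof}
Let $H$ be obtained from $G$ by deleting the edges of all flaps. Replacing all flaps on a longest cycle of $G$ by their bases gives a cycle in $H$. So \whp{} $L(H)\ge L(G)/3\ge\alpha n/3$, and it is enough to show that \whp{} $L(G)\ge L(H)+2n/d^4$.

By a fixed rule depending only on $H$, choose a longest cycle $C$ of $H$ and a largest family of vertex-disjoint $4$-cycles $Q_i=u_iu_i'v_i'v_i$ of $Q^d$ such that $u_iv_i\in E(C)$ and $u_i',v_i'$ are isolated in $H$. Isolated vertices of $G$ are isolated in $H$. So, by Lemma~\ref{l:links}(a), \whp{} $C$ contains a matching of $\alpha n/7$ edges, each lying in at least $d^{0.9}$ such $4$-cycles. Every vertex lies in at most $d$ of the $4$-cycles that arise from this matching. Hence \whp{} our family has at least $\alpha nd^{0.9}/(28d)\ge n/d^{0.2}$ members.

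Let $P_i$ be the path $u_iu_i'v_i'v_i$. Obtain $H'\supseteq H$ from $G$ by deleting the edges of those $P_i$ that are flaps of $G$. Call $i$ \emph{clean} if $u_i'$ and $v_i'$ are isolated in $H'$, and neither $u_i$ nor $v_i$ lies on a $4$-cycle of $H'$. If $i$ is not clean, then $Q_i$ meets a $4$-cycle of $G$. The expected number of $4$-cycles in $G$ is at most $nd^2p^4=o(n/d)$. So \whp{} at least $n/d^{0.3}$ indices are clean.

Condition on the pair $(H,H')$, which determines the clean indices. We claim that the events $P_i\subseteq G$, for clean $i$, are then independent, each with probability
\[\frac{p^3}{p^3+(1-p)^3}\ge p^3.\]
Every graph consistent with $(H,H')$ has the form $H'\cup\bigcup_{j\in X}P_j$, where the paths $P_j$ with $j\in X$ are flaps of it. Let $i$ be clean, let $G_0=H'\cup\bigcup_{j\in X}P_j$ with $i\notin X$, and let $G_1=G_0\cup P_i$. The probabilities of $G_1$ and $G_0$ are in the ratio $p^3:(1-p)^3$. So the claim follows if we show that, whenever one of these two graphs is consistent with $(H,H')$, so is the other.

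Suppose that one of them is consistent. Since the cycles $Q_j$ are disjoint, the paths $P_j$ with $j\in X$ are flaps of both graphs. Also $P_i$ is a flap of $G_1$, because $u_i',v_i'$ are isolated in $G_0$ and $u_iv_i$ is an edge of $C$. Every $4$-cycle of $G_1$ therefore either lies in $H'$ or equals $Q_j$ for some $j\in X\cup\{i\}$. As $i$ is clean, $Q_i$ is vertex-disjoint from all other $4$-cycles of $G_1$. So adding $P_i$ changes no degree on those $4$-cycles, and the flaps of $G_1$ are exactly those of $G_0$ together with $P_i$. Thus $G_0$ and $G_1$ give the same pair $(H,H')$, proving the claim.

By Chernoff's bound, \whp{} at least $p^3n/(2d^{0.3})\ge n/d^4$ of the paths $P_i$ lie in $G$. Inserting them into $C$ gives $L(G)\ge L(H)+2n/d^4$.
\end{proof}

The second lemma says that we may plant many short paths in $G$ without noticeably changing its distribution. It is an instance of the standard second moment comparison between a planted and an unplanted model. Let $\cR$ be the set of all paths in $Q^d$ of length between $1$ and $k$, so that $n\le|\cR|\le nd^{2k}$. Let $R_1,\ldots,R_t$, with $t=2^{d/10}$, be uniformly random members of $\cR$, independent of each other and of $G$. Set
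\[G'=G\cup R_1\cup\cdots\cup R_t.\]

\begin{lemma}\label{l:plant}
We have $\dtv(G,G')\le2^{-d/4}$, and \whp{} $L(G')\le L(G)+n/d^5$.
\end{lemma}
\begin{proof}
For a fixed path $R$, the graph $G\cup R$ is distributed as $G$ conditioned on $R\subseteq G$. So the law of $G\cup R_1$ has density
\[Y=\frac1{|\cR|}\sum_{R\in\cR}p^{-|E(R)|}\mathbf 1_{R\subseteq G}\]
with respect to the law of $G$. Edge-disjoint paths give independent terms, and each path of $\cR$ shares an edge with at most $d^{2k}$ paths of $\cR$. As $p\ge1/d$, we get $\mathrm{Var}\,Y\le d^{4k}/n$. Hence
\[\dtv(G,G\cup R_1)\le\EE|Y-1|\le d^{2k}2^{-d/2}.\]
Adding an independent random path to each of two random graphs cannot increase the distance between their laws. By the triangle inequality, $\dtv(G,G')\le td^{2k}2^{-d/2}\le2^{-d/4}$.

It follows that $\EE[L(G')-L(G)]\le2^{-d/4}n$. Since $L(G')\ge L(G)$, Markov's inequality gives the second assertion.
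\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum} for the lengths in $I_3$]
By Lemma~\ref{l:plant}, it is enough to show that \whp{} $G'$ contains cycles of all even lengths in $[n/d^6,L(G')]$.

Condition on a graph $G$ satisfying Lemmas~\ref{l:links} and~\ref{l:flaps}, and let $C$ be a longest cycle of $G$. Put $s=n/d^{12}$ and fix an even $\ell\in[n/d^6,L(G)-3s]$. Each flap on $C$ lies in $\ell-2$ of the $|C|\le n$ subpaths of $C$ of length $\ell$. So one such subpath $P$ contains at least
\[\frac{\ell-2}n\cdot\frac n{d^4}\ge\frac n{2d^{10}}\]
flaps. Let $A$ be the $s$ vertices preceding $P$ on $C$, and $B$ the $s$ vertices following it. By Lemma~\ref{l:links}(b), each $R_j$ is an $(A,B)$-link with probability at least $d^{-6k}$. So some $R_j$ is such a link, except with probability $\exp(-t/d^{6k})=o(1/n)$.

The interior of a link avoids $C$. Together with the arc of $C$ through $P$, the link therefore forms a cycle in $G'$ that contains $P$ and has even length between $\ell$ and $\ell+2s+k$. Replacing at most $s+k\le n/(2d^{10})$ of the flaps on $P$ by their bases gives a cycle of length exactly $\ell$. By a union bound, \whp{} $G'$ contains cycles of all even lengths in
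\[[\,n/d^6,\;L(G)-3s\,].\]

By Lemma~\ref{l:plant}, the conclusion of Lemma~\ref{l:flaps} also holds \whp{} for $G'$. So \whp{} $G'$ contains cycles of all even lengths in
\[[\,L(G')-2n/d^4,\;L(G')\,].\]
Finally, \whp{} $L(G')\le L(G)+n/d^5$, and then these two intervals overlap. This completes the proof.
\end{proof}

\end{document}
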